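\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\two}{\mathbf{2}}
\newcommand{\f}{\widehat}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Five-Linear Estimates of Brascamp-Lieb Type]{A Short Proof of the Five-Linear Singular Integral Estimates of Brascamp-Lieb Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Muscalu and Zhai established the full range of Lebesgue estimates for a five-linear singular integral of Brascamp-Lieb type by combining several stopping-time decompositions. We derive their theorem, with all of its $L^\infty$ endpoints, from the Littlewood-Paley and Fefferman-Stein inequalities. The proof consists of two estimates for sequences of band-limited functions, one for products and one for partial sums, each applied twice. The same argument bounds the general bi-parameter trilinear flag paraproduct, a question which Muscalu and Zhai left open.
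\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}
A Brascamp-Lieb inequality controls a product of functions, each composed with a linear projection, by a product of Lebesgue norms. An elementary example in the plane is
\begin{equation}\label{basic}
\|f_1(x)f_2(x)g_1(y)g_2(y)h(x,y)\|_{r}\le \|f_1\|_{p_1}\|f_2\|_{q_1}\|g_1\|_{p_2}\|g_2\|_{q_2}\|h\|_{s},
\end{equation}
where $\frac1{p_1}+\frac1{q_1}=\frac1{p_2}+\frac1{q_2}=\frac1r-\frac1s$. Muscalu and Zhai \cite{mz} proved a singular version of \eqref{basic}. For Schwartz functions $F_1,F_2,h$ on $\R^2$, set
\begin{equation}\label{operator}
T_{ab}(F_1,F_2,h)(x,y):=\int_{\R^6}a(\xi',\eta')\,b(\xi,\eta)\,\f{F_1}(\xi_1,\eta_1)\f{F_2}(\xi_2,\eta_2)\f h(\xi_3,\eta_3)\,e^{2\pi i\sum_{j}(x\xi_j+y\eta_j)}\,d\xi\, d\eta,
\end{equation}
where $\xi,\eta\in\R^3$, $\xi'=(\xi_1,\xi_2)$ and $\eta'=(\eta_1,\eta_2)$. The symbols are smooth where both of their arguments are nonzero, and there they satisfy
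\begin{equation}\label{symbols}
|\partial_{\xi'}^\alpha\partial_{\eta'}^\beta a|\lesssim|\xi'|^{-|\alpha|}|\eta'|^{-|\beta|},\qquad
|\partial_{\xi}^\alpha\partial_{\eta}^\beta b|\lesssim|\xi|^{-|\alpha|}|\eta|^{-|\beta|}
\end{equation}
for $|\alpha|+|\beta|\le100$. The five-linear operator of \cite{mz} is $T_{ab}(f_1\otimes g_1,f_2\otimes g_2,h)$. When $a=b=1$ it is the product in \eqref{basic}.

\subsection{Connection with Other Multilinear Objects}
When $a=1$, the operator \eqref{operator} is a bi-parameter multiplier of the kind treated by Muscalu, Pipher, Tao and Thiele \cite{mptt}. The one-parameter analogue of \eqref{operator} is the flag paraproduct, which was bounded by Muscalu \cite{m} and studied on Hardy spaces by Miyachi and Tomita \cite{mt}.

The proof in \cite{mz} estimates discrete models by means of sizes, energies and three stopping-time decompositions. It treats Haar models first, passes to smooth ones, and concludes by interpolating restricted weak-type bounds. The closest other work is that of Lu, Pipher and Zhang \cite{lpz}. They reduce \eqref{operator} to bi-parameter multipliers and certain tensor product symbols, and obtain a second proof of the five-linear estimates when all the exponents are finite. Their argument does not reach the $L^\infty$ cases.

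For general $F_1,F_2$, the boundedness of \eqref{operator} is a question of Muscalu. It is recorded as open in \cite{mz} and \cite{bz}, and \cite{lpz} reduces its case of finite exponents to a conjecture. We know of no earlier solution.

\subsection{Methodology}
After the symbols are expanded, $T_{ab}$ becomes a sum over scales $k\in\Z^2$ of terms $U_k\cdot(\psi_k*h)$, where $U_k$ is essentially a partial sum of a paraproduct of $F_1$ and $F_2$. It is therefore built from two operations on sequences of band-limited functions:
\begin{enumerate}
\item \textbf{products} with a sequence $(\psi_k*h)_k$, which obey H\"older's inequality even when $h\in L^\infty$;
\item \textbf{partial sums}, which turn an $\ell^1$ norm, or the $\ell^2$ norm of a lacunary sequence, into an $\ell^\infty$ norm.
\end{enumerate}
The simplification comes from estimating the whole sequence $(U_k)$ in a mixed norm. Both operations are bounded in such norms for Lebesgue exponents below $1$ as well, so they can be composed directly. No stopping time, interpolation or earlier multilinear theorem is needed.

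The two estimates have classical antecedents. The second compares a maximal function with a square function, as in the product Hardy space theory of Gundy and Stein \cite{gs}; see \cite{bm} for related vector-valued inequalities. The first is a Carleson embedding, and the way we factor a sequence is modelled on \cite{fj} and \cite{cv}. We prove both from a single weighted lemma. One half of it is a variant of Peetre's inequality \cite{p}. The other half takes the localization by compactly supported kernels familiar from \cite{cf} and performs it on all level sets of a weight at once, by means of a Hilbert-valued function. Square functions containing averages of a weight were also used for product-space $L^\infty$ endpoints in \cite{lmv}. The expansion of the symbols goes back to Coifman and Meyer \cite{cm}, and the proof of Lemma \ref{unweighted} follows a device of \cite{dr}.

\subsection{Structure}
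Section \ref{sec_results} states the theorems and Section \ref{sec_prelim} collects the classical tools. The model operator is defined in Section \ref{sec_model}. Section \ref{sec_blocks} proves the two estimates, and Section \ref{sec_proof} applies them to the model. The Appendix expands $T_{ab}$ into models.

\section{Main Results}\label{sec_results}
Throughout, $a$ and $b$ satisfy \eqref{symbols}, and
\[
0<t<\infty,\qquad 1<s\le\infty,\qquad \frac1r=\frac1t+\frac1s .
\]
The inputs are Schwartz functions; Remark \ref{extension} extends the operator to the full Lebesgue spaces.

\begin{theorem}[Muscalu-Zhai]\label{main}
If $1<p_1,q_1,p_2,q_2\le\infty$ and $\frac1{p_1}+\frac1{q_1}=\frac1{p_2}+\frac1{q_2}=\frac1t$, then
\[
\|T_{ab}(f_1\otimes g_1,f_2\otimes g_2,h)\|_{r}\lesssim\|f_1\|_{p_1}\|f_2\|_{q_1}\|g_1\|_{p_2}\|g_2\|_{q_2}\|h\|_{s}.
\]
\end{theorem}

This contains Theorems 2.1 and 2.2 of \cite{mz} and the symmetric cases listed after them. The proof also gives the following.

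\begin{theorem}\label{general}
If $1<p,q\le\infty$ and $\frac1p+\frac1q=\frac1t$, then
\[
\|T_{ab}(F_1,F_2,h)\|_r\lesssim\|F_1\|_p\|F_2\|_q\|h\|_s .
\]
\end{theorem}

We treat the two together, writing either right hand side as $\mathcal N\|h\|_s$ and putting $F_j=f_j\otimes g_j$ in Theorem \ref{main}. In both theorems $t\ge r>\frac13$.

\section{Preliminaries}\label{sec_prelim}

\subsection{Terminology}
We work on $\R^d$ with $d\in\{1,2\}$, and $m$ always labels a coordinate. For $k\in\Z^d$, write $2^kz=(2^{k_m}z_m)_m$, and for a kernel $\phi$ write $\phi_k(z)=2^{k_1+\dots+k_d}\phi(2^kz)$. Inequalities between vectors, and reciprocals of vectors, are understood coordinatewise. Let $\jp z=1+|z|$ and $\two=(2,\dots,2)$. A \emph{box} is a product of compact intervals.

\begin{definition}
A \emph{band-limited sequence} with box $\Gamma$ is a family $A=(A_k)_{k\in\Z^d}$ of Schwartz functions, finitely many of them nonzero, with $\operatorname{supp}\f{A_k}\subseteq2^k\Gamma$. It is \emph{lacunary in the variable $m$} if $\Gamma$ does not meet $\{\zeta_m=0\}$.
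\end{definition}

\begin{definition}
A \emph{bump} with box $\Gamma$ and \emph{type} $\rho\in\{2,\infty\}^d$ is a tensor product $\phi$ of $d$ Schwartz functions of one variable, such that $\operatorname{supp}\f\phi\subseteq\Gamma$ and $\Gamma$ does not meet $\{\zeta_m=0\}$ whenever $\rho_m=2$. Nothing is required when $\rho_m=\infty$. We set $[\phi]:=\max_{\alpha_1,\dots,\alpha_d\le9}\|\partial^\alpha\f\phi\|_\infty$.
\end{definition}

Implicit constants may depend on exponents and boxes. Only finitely many boxes occur in the proof of the theorems.

\begin{definition}
For $\rho\in[1,\infty]^d$, let $|A|_\rho$ be the iterated norm which is $\ell^{\rho_m}$ in the index $k_m$, with the smaller exponent on the outside. Put $\|A\|_{p,\rho}:=\big\||A|_\rho\big\|_{L^p}$. We also write $\|A_k\|_{p,\rho}$ for this quantity.
\end{definition}

By Minkowski's inequality, $|A|_\rho$ is the larger of the two possible iterated norms. Hence H\"older's inequality $|A_kB_k|_\tau\le|A|_\rho|B|_\sigma$ holds when $\frac1\tau=\frac1\rho+\frac1\sigma$. For $p\ge\frac13$, the quantity $\|\cdot\|_{p,\rho}^{1/3}$ is subadditive.

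\subsection{Useful Operators - Definitions and Theorems}
Let $Mv(z)$ be the supremum of the averages of $|v|$ over boxes containing $z$. Let $M_kv(z)$ be the supremum over those boxes whose $m$-th side has length at least $2^{-k_m}$ for every $m$. Put
\[
\M v:=(M|v|^{1/3})^3,\qquad \M_kv:=(M_k|v|^{1/3})^3\le\M v .
\]
Enlarging a box that contains $z$ until it contains $z'$ shows that
\begin{equation}\label{slow}
\M_kv(z)\le\jp{2^k(z-z')}^6\,\M_kv(z').
\end{equation}
Summing over dyadic annuli shows that
\begin{equation}\label{kernel}
|\chi_k*v|\lesssim M_kv\le Mv\qquad\text{if }|\chi(z)|\lesssim\jp z^{-3}.
\end{equation}
We quote two classical results. For Hilbert-valued functions, $|\cdot|$ denotes the norm.

\begin{theorem}\label{classical}
Let $1<p<\infty$.
\begin{enumerate}
\item \textup{(Fefferman-Stein \cite{fs}; \cite{b} for iterated norms.)} If $\rho\in(1,\infty]^d$, then $\|Mv_k\|_{p,\rho}\lesssim\|v_k\|_{p,\rho}$.
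\item \textup{(Littlewood-Paley; see \cite[Section 6.1]{g}.)} If $\Theta$ is a tensor product of $d$ Schwartz functions of integral zero and $H$ takes values in a separable Hilbert space, then $\|\Theta_k*H\|_{p,\two}\lesssim\|H\|_p$.
\end{enumerate}
\end{theorem}

The statements on $\R^2$ follow by applying those on $\R$ in each variable. In (1), an infinite exponent is innermost, and the corresponding supremum can be moved inside $M$. Applying (1) to $|v_k|^{1/3}$ gives
\begin{equation}\label{FS}
\|\M v_k\|_{q,\rho}\lesssim\|v_k\|_{q,\rho}\qquad\text{for }\tfrac13<q<\infty,\ \rho\in[1,\infty]^d .
\end{equation}

A \emph{truncation} for $\rho\in\{2,\infty\}^d$ is one of the following families of sets $(E_k)_{k\in\Z^d}$: either $E_k=\R^d$ for all $k$, or, only if $\rho=\two$, $E_k=\{z:\kappa(z)\ge k\}$ for a measurable $\kappa:\R^d\to\Z^d$. No constant will depend on $\kappa$.

\begin{lemma}\label{unweighted}
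Let $\theta\in C_c^\infty(\R)$ be real and even, and let $\rho\in\{2,\infty\}^d$. Let $\Theta$ be the tensor product whose $m$-th factor is $\theta'$ if $\rho_m=2$ and $\theta$ if $\rho_m=\infty$. For $1<p<\infty$, every truncation for $\rho$ and every Hilbert-valued $H$,
\[
\|\Theta_k*(1_{E_k}H)\|_{p,\rho}\lesssim\|H\|_p .
\]
\end{lemma}

\begin{proof}
If $E_k=\R^d$, dominate each convolution with $\theta$ by the maximal function in that variable, and use both parts of Theorem \ref{classical}. Otherwise $\rho=\two$, and by duality it suffices to prove
\begin{equation}\label{dual}
\Big\|\sup_l\Big|\sum_{k\le l}\Theta_k*v_k\Big|\Big\|_{p'}\lesssim\|v\|_{p',\two}
\end{equation}
for finitely many Hilbert-valued $v_k$. We may restrict $k$, and then $l$, to one coset of $3\Z^d$.

Take a smooth $\beta$ supported where $\frac12\le|\zeta_m|\le2$ for all $m$, with $\sum_{n\in\Z^d}\beta(2^{-n}\zeta)=1$ almost everywhere. Define $\chi^n$ by $\f{\chi^n}(\zeta)=\f\Theta(2^n\zeta)\beta(\zeta)$. Since $\f{\theta'}$ is a Schwartz function vanishing at $0$, we have $|\chi^n(z)|\lesssim2^{-|n|}\jp z^{-3}$, and $\Theta_k=\sum_n\chi^n_{k+n}$.

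Fix $n$ and put $B_k=\chi^n_{k+n}*v_k$. If $\f\Phi\in C_c^\infty((-4,4)^d)$ equals $1$ on $[-2,2]^d$, then $\sum_{k\le l}B_k=\Phi_{l+n}*\sum_kB_k$. Using in turn the maximal theorem, the dual of Theorem \ref{classical}(2), and \eqref{kernel} with Theorem \ref{classical}(1), we get
\[
\Big\|\sup_l\Big|\sum_{k\le l}B_k\Big|\Big\|_{p'}\lesssim\Big\|\sum_kB_k\Big\|_{p'}\lesssim\|B\|_{p',\two}\lesssim2^{-|n|}\|v\|_{p',\two}.
\]
Summing in $n$ gives \eqref{dual}.
\end{proof}

\section{Model Operators}\label{sec_model}

\begin{definition}
A pair or triple of bumps on $\R^2$, with boxes $\Gamma^j$ and types $\rho^j$, is \emph{admissible} if for each $m\in\{1,2\}$ one of the following holds:
\begin{enumerate}
\item exactly two of the numbers $\rho^j_m$ equal $2$;
\item exactly one of them equals $2$, and $\sum_j\Gamma^j$ does not meet $\{\zeta_m=0\}$.
\end{enumerate}
\end{definition}

\begin{definition}
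Let $(\phi^1,\phi^2)$ and $(\psi^1,\psi^2,\psi^3)$ be admissible, with $[\phi^j],[\psi^j]\le1$. Let $(a_i)_{i\in\Z^2}$ and $(b_k)_{k\in\Z^2}$ be finitely supported and bounded by $1$. The \emph{model operator} is
\[
\Pi(F_1,F_2,h):=\sum_kU_k\cdot(\psi^3_k*h),\qquad
U_k:=b_k\sum_ia_i\,(\phi^1_i*\psi^1_k*F_1)(\phi^2_i*\psi^2_k*F_2).
\]
\end{definition}

\begin{theorem}\label{model}
In the setting of either Theorem \ref{main} or Theorem \ref{general}, $\|\Pi(F_1,F_2,h)\|_r\lesssim\mathcal N\|h\|_s$.
\end{theorem}

The Appendix deduces the two main theorems from Theorem \ref{model}.

\section{Products and Partial Sums}\label{sec_blocks}

\subsection{Useful Facts about Band-Limited Sequences}
In this section $t$ is any exponent in $(\frac13,\infty)$.

\begin{proposition}[Products]\label{product}
Let $A$ be a band-limited sequence on $\R^d$ and $\phi$ a bump of type $\sigma$. Suppose that $1<s\le\infty$, $\frac1r=\frac1t+\frac1s$, and that $\rho,\tau\in[1,\infty]^d$ satisfy $\frac1\tau=\frac1\rho+\frac1\sigma$. Then for Schwartz functions $h$,
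\[
\|A_k\cdot(\phi_k*h)\|_{r,\tau}\lesssim[\phi]\,\|A\|_{t,\rho}\|h\|_s .
\]
\end{proposition}

For $D\subseteq\{1,2\}$, let $(\Sigma_DA)_k$ be the sum of the $A_i$ with $i_m\le k_m$ for $m\in D$ and $i_m=k_m$ for $m\notin D$. Let $\rho^D$ be obtained from $\rho$ by changing $\rho_m$ to $\infty$ for each $m\in D$.

\begin{proposition}[Partial Sums]\label{sums}
Let $\rho\in\{1,2\}^2$ and $D\subseteq\{1,2\}$. Let $A$ be a band-limited sequence on $\R^2$ which is lacunary in every variable $m\in D$ with $\rho_m=2$. Then
\[
\|\Sigma_DA\|_{t,\rho^D}\lesssim\|A\|_{t,\rho}.
\]
\end{proposition}

Both follow from the next lemma. A \emph{weight} is a bounded measurable function which is positive almost everywhere. Band-limited functions are real analytic, so $|A|_\rho$ is a weight for every nonzero band-limited sequence $A$.

\begin{lemma}\label{weighted}
The following hold with constants independent of the weight $W$.
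\begin{enumerate}
\item If $A$ is band-limited, $\frac13<q<\infty$ and $\rho\in[1,\infty]^d$, then
\[
\|A_k/\M_kW\|_{q,\rho}\lesssim\|A_k/W\|_{q,\rho}.
\]
\item If $\phi$ is a bump of type $\rho$, $(E_k)$ is a truncation for $\rho$, $1<p<\infty$ and $h$ is bounded, then
\[
\|\M_kW\cdot(\phi_k*(1_{E_k}h))\|_{p,\rho}\lesssim[\phi]\,\|h\,\M W\|_p .
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma \ref{weighted}}
(1) By \eqref{FS}, it is enough to show that
\begin{equation}\label{pointwise}
|A_k(z)|\lesssim\M_kW(z)\cdot\M(A_k/W)(z).
\end{equation}
After a dilation and a translation, $k=0$ and $z=0$. Fix a Schwartz function $\chi$ with $\chi(0)=1$ and $\f\chi$ compactly supported. Then $B=\chi A_0$ has its spectrum in a fixed compact set, so
$\|B\|_\infty\lesssim\|B\|_1\le\|B\|_\infty^{5/6}\int|B|^{1/6}$.
By the Cauchy-Schwarz inequality,
\[
|A_0(0)|^{1/3}\lesssim\Big(\int|\chi A_0|^{1/6}\Big)^2\le\int|\chi|^{1/6}W^{1/3}\cdot\int|\chi|^{1/6}|A_0/W|^{1/3}.
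\]
Applying \eqref{kernel} to both integrals and cubing gives \eqref{pointwise}.

\medskip
(2) Choose a real even $\theta\in C_c^\infty((-1,1))$ such that $\f\theta$ has no zero on the sides of the box of $\phi$. Any sufficiently concentrated nonnegative even function of integral $1$ will do. With $\Theta$ as in Lemma \ref{unweighted}, $\f\Theta$ has no zero on that box. Thus $\phi=\chi*\Theta$, where $\f\chi=\f\phi/\f\Theta$ and $|\chi(z)|\lesssim[\phi]\jp z^{-9}$. By \eqref{slow} and \eqref{kernel},
\begin{equation}\label{compact}
\M_kW\cdot|\phi_k*(1_{E_k}h)|\lesssim[\phi]\,M\big(\M_kW\cdot|\Theta_k*(1_{E_k}h)|\big).
\end{equation}

Now define a function $H$ with values in $L^2((0,\infty),d\lambda)$ by
\[
H(z)(\lambda):=h(z)\,1_{\{\lambda<\M W(z)^2\}},\qquad\text{so that}\quad|H|=|h|\,\M W .
\]
If $z-z'\in\operatorname{supp}\Theta_k$, then $\M W(z')\ge3^{-6}\M_kW(z)$ by \eqref{slow}. Therefore, as a function of $\lambda$, $\Theta_k*(1_{E_k}H)(z)$ equals the constant $\Theta_k*(1_{E_k}h)(z)$ on the interval $0<\lambda<(3^{-6}\M_kW(z))^2$. Taking the norm in $\lambda$ gives
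\[
\M_kW\cdot|\Theta_k*(1_{E_k}h)|\le3^6\,|\Theta_k*(1_{E_k}H)|.
\]
Insert this in \eqref{compact}, and apply Theorem \ref{classical}(1) and Lemma \ref{unweighted}. \qed

\subsection{Proof of Proposition \ref{product}}
Lemma \ref{weighted}(2) with $W=1$ says that
\begin{equation}\label{linear}
\|\phi_k*h\|_{s,\sigma}\lesssim[\phi]\,\|h\|_s\qquad\text{for }1<s<\infty .
\end{equation}
With H\"older's inequality this settles the case $s<\infty$. If $s=\infty$ and $A\neq0$, take $W=|A|_\rho^{1/3}$. By H\"older's inequality, Lemma \ref{weighted} and \eqref{FS},
\begin{align*}
\|A_k\cdot(\phi_k*h)\|_{t,\tau}&\le\|A_k/\M_kW\|_{3t/2,\rho}\,\|\M_kW\cdot(\phi_k*h)\|_{3t,\sigma}\\
&\lesssim[\phi]\,\|W^2\|_{3t/2}\,\|W\|_{3t}\,\|h\|_\infty=[\phi]\,\|A\|_{t,\rho}\|h\|_\infty .
\end{align*}
This is the required bound, since $r=t$. \qed

\subsection{Proof of Proposition \ref{sums}}
First let $A$ be a band-limited sequence on $\R^d$ which is lacunary in every variable, and put $N=\sup_k|\sum_{i\le k}A_i|$ and $S=|A|_\two$. We claim that for every weight $W$ and $1<p<\infty$,
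\begin{equation}\label{twoweight}
\|N/\M W\|_p\lesssim\|S/W\|_p .
\end{equation}
Choose a measurable $\kappa(z)$ at which the supremum is attained, and let $E_i=\{\kappa\ge i\}$. Take a bump $\phi$ of type $\two$ with $\f\phi(-\zeta)=1$ on the box of $A$. For bounded $u$ of compact support, Lemma \ref{weighted} gives
\begin{align*}
\Big|\int u\sum_{i\le\kappa}A_i\Big|=\Big|\sum_i\int A_i\cdot(\phi_i*(1_{E_i}u))\Big|
&\le\|A_i/\M_iW\|_{p,\two}\,\|\M_iW\cdot(\phi_i*(1_{E_i}u))\|_{p',\two}\\
&\lesssim\|S/W\|_p\,\|u\,\M W\|_{p'} .
\end{align*}
The claim follows by duality.

Now let $A\ne0$ be as in the proposition. If no $m\in D$ has $\rho_m=2$, the conclusion is the triangle inequality. Two cases remain.

\medskip\noindent
\textbf{Case I: $D=\{1,2\}$ and $\rho=\two$.} Apply \eqref{twoweight} with $W=S^{2/3}$, and then \eqref{FS}:
\[
\|N\|_t\le\|N/\M W\|_{3t}\|\M W\|_{3t/2}\lesssim\|S^{1/3}\|_{3t}\|S^{2/3}\|_{3t/2}=\|S\|_t .
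\]

\noindent
\textbf{Case II: exactly one $m\in D$ has $\rho_m=2$.} Say $m=1$, and write $\sigma=\rho_2$. Fix $y$. For $j\in\Z$, let $N_j$ and $S_j$ be the functions $N$ and $S$ of the lacunary sequence $(A_{(i,j)}(\cdot,y))_{i\in\Z}$ on $\R$, discarding those $j$ for which it vanishes. Then
\begin{equation}\label{slices}
|\Sigma_DA|_{\rho^D}\le|N_j|_\sigma,\qquad V:=|S_j|_\sigma\le|A|_\rho .
\end{equation}
The first inequality holds also when $2\in D$, because then $\sigma=1$. Choose a finite $p>\max(t,2)$, and put
\[
\frac1q=\frac1t-\frac1p,\qquad\frac1\mu=\frac1\sigma-\frac1p,\qquad W_j=S_j^{1-\sigma/p}\,V^{(\sigma-t)/p}.
\]
The $W_j$ are weights, with $|S_j/W_j|_p=V^{t/p}$ and $|W_j|_\mu=V^{t/q}$. Taking norms in $x$, we obtain from H\"older's inequality, \eqref{twoweight} for each $j$, and \eqref{FS} that
\[
\|N_j\|_{t,\sigma}\le\|N_j/\M W_j\|_{p,p}\,\|\M W_j\|_{q,\mu}\lesssim\|V^{t/p}\|_p\|V^{t/q}\|_q=\|V\|_t .
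\]
Raise this to the power $t$, integrate in $y$, and use \eqref{slices}. \qed

\section{Proof of Theorem \ref{model}}\label{sec_proof}

\subsection{The inner product}
Let $\omega^1,\omega^2$ be bumps on $\R^2$ of types $\rho^1,\rho^2$, and let $\frac1\rho=\frac1{\rho^1}+\frac1{\rho^2}$. Then
\begin{equation}\label{bilinear}
\|(\omega^1_i*F_1)(\omega^2_i*F_2)\|_{t,\rho}\lesssim[\omega^1][\omega^2]\,\mathcal N .
\end{equation}
Indeed, in the setting of Theorem \ref{general} one of $p,q$ is finite, say $p$. Apply \eqref{linear} to $F_1$, and then Proposition \ref{product} with $A_i=\omega^1_i*F_1$ and $h=F_2$. (Restrict $i$ to a finite set and use monotone convergence.) This argument works on $\R$ as well. In the setting of Theorem \ref{main}, the left hand side of \eqref{bilinear} is the product of two such one-dimensional norms, one for $f_1,f_2$ and one for $g_1,g_2$, and \eqref{bilinear} follows again. The tensor product structure of the inputs is used nowhere else.

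\subsection{The inner sum}
Let $\sigma^j$ be the type of $\psi^j$, and put $\frac1\sigma=\frac1{\sigma^1}+\frac1{\sigma^2}$. We show that
\begin{equation}\label{U}
\|U\|_{t,\sigma}\lesssim\mathcal N .
\end{equation}
Let $D=\{m:\sigma_m=\infty\}$, and for $n\in\Z^2$ set
\[
B^n_i:=a_i\,\big((\phi^1*\psi^1_n)_i*F_1\big)\big((\phi^2*\psi^2_n)_i*F_2\big),\qquad\text{so that}\quad U_k=b_k\sum_iB^{k-i}_i .
\]
The Fourier transform of $\phi^j*\psi^j_n$ is $\f{\phi^j}(\zeta)\f{\psi^j}(2^{-n}\zeta)$. For each $m$, one of $\f{\phi^1},\f{\phi^2}$ vanishes near $\{\zeta_m=0\}$. For $m\notin D$, so does one of $\f{\psi^1},\f{\psi^2}$. Hence there is a constant $C$ such that $B^n=0$ unless
\begin{equation}\label{range}
n_m\ge-C\ \text{ for all }m,\qquad n_m\le C\ \text{ for }m\notin D .
\end{equation}
Let $\delta B^n$ be obtained from $B^n$ by taking the backward difference in $n_m$ for each $m\in D$. It too vanishes outside \eqref{range}, and telescoping gives
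\begin{equation}\label{telescope}
U_k=b_k\sum_n(\Sigma_D\,\delta B^n)_{k-n}.
\end{equation}
(For one variable in $D$, this is the identity $\sum_{n\le k-i}(B^n_i-B^{n-1}_i)=B_i^{k-i}$.)

Fix $n$ satisfying \eqref{range}. By the product rule for differences, $\delta B^n$ is a sum of at most four sequences
\[
a_i\,(\omega^1_i*F_1)(\omega^2_i*F_2).
\]
Here $\omega^j$ is a bump. The $m$-th factor of $\f{\omega^j}$ is that of $\f{\phi^j}$ multiplied by one of
\[
w(2^{-n_m}\zeta_m),\qquad w(2^{1-n_m}\zeta_m),\qquad w(2^{-n_m}\zeta_m)-w(2^{1-n_m}\zeta_m),
\]
where $w$ is the $m$-th factor of $\f{\psi^j}$. For $m\notin D$ only the first expression occurs. For each $m\in D$ the third occurs in one of $\omega^1,\omega^2$, and on bounded intervals it is $O(2^{-n_m})$ together with its first nine derivatives. Consequently $[\omega^1][\omega^2]\lesssim2^{-|n|}$.

In a variable $m\in D$, give $\omega^j$ the type of $\phi^j$ and the side of its box. In a variable $m\notin D$, give it the type of $\psi^j$ and $2^{n_m}$ times the side of its box. By \eqref{range}, finitely many boxes arise. The exponent $\rho$ of \eqref{bilinear} then lies in $\{1,2\}^2$ and satisfies $\rho^D=\sigma$. Since $(\phi^1,\phi^2)$ is admissible, $\delta B^n$ is lacunary in every $m\in D$ with $\rho_m=2$. Proposition \ref{sums} and \eqref{bilinear} now give
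\[
\|\Sigma_D\,\delta B^n\|_{t,\sigma}\lesssim\|\delta B^n\|_{t,\rho}\lesssim2^{-|n|}\mathcal N .
\]
The cube roots of these bounds are summable in $n$, so \eqref{telescope} yields \eqref{U}.

\subsection{The outer product and sum}
The sequences $U_k$ and $A_k:=U_k\cdot(\psi^3_k*h)$ are band-limited, and the box of $A$ is the sum of the boxes of $\psi^1,\psi^2,\psi^3$. Put $\frac1\tau=\frac1\sigma+\frac1{\sigma^3}$. By admissibility, $\tau\in\{1,2\}^2$ and $A$ is lacunary in every $m$ with $\tau_m=2$. Proposition \ref{sums} with $D=\{1,2\}$, Proposition \ref{product} and \eqref{U} give
\[
\|\Pi(F_1,F_2,h)\|_r\lesssim\|A\|_{r,\tau}\lesssim\|U\|_{t,\sigma}\|h\|_s\lesssim\mathcal N\|h\|_s .
\]
This proves Theorem \ref{model}. \qed

\section{Appendix - Reduction to Model Operators}

Take $\gamma\in C_c^\infty(\R^3\setminus\{0\})$ with $\sum_{l\in\Z}\gamma(2^{-l}\xi)=1$ for $\xi\ne0$. A nonzero point has either at least two nonzero coordinates, or exactly one, in which case the sum of its coordinates is nonzero. It is therefore the center of a closed cube $Q=I_1\times I_2\times I_3$ of side less than $1$ such that either two of the $I_j$ avoid $0$, or one of them avoids $0$ and so does $I_1+I_2+I_3$. Mark these two intervals, or this one interval. By compactness, $\gamma$ is a finite sum of smooth functions $\gamma_Q$ supported in the interiors of such cubes.

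Fix two of the cubes, $Q$ and $Q'$. By \eqref{symbols}, the functions
\[
b(2^{k_1}\xi,2^{k_2}\eta)\,\gamma_Q(\xi)\gamma_{Q'}(\eta),\qquad k\in\Z^2,
\]
are uniformly bounded in $C^{100}$. Expand them in Fourier series on a unit cube containing $Q\times Q'$. The coefficients satisfy $|b_{k,\nu}|\lesssim\jp\nu^{-100}$ for $\nu\in\Z^6$. Multiply each series by a fixed product of six one-dimensional cutoffs, which is supported in $Q\times Q'$ and equals $1$ on the support of $\gamma_Q\otimes\gamma_{Q'}$. Undoing the dilations and summing, we find for $\xi,\eta\neq0$ that
\begin{equation}\label{expansion}
b(\xi,\eta)=\sum_{Q,Q'}\sum_{\nu\in\Z^6}\sum_{k\in\Z^2}b_{k,\nu}\prod_{j=1}^3\f{\psi^{j,\nu}}(2^{-k_1}\xi_j,2^{-k_2}\eta_j),
\end{equation}
where the dependence on $Q,Q'$ is suppressed. Each $\f{\psi^{j,\nu}}$ is a fixed cutoff times an exponential, so $\psi^{j,\nu}$ is a bump with box $I_j\times I'_j$ and $[\psi^{j,\nu}]\lesssim\jp\nu^{18}$. Giving it type $2$ in exactly those variables whose interval is marked makes the triple admissible. Since $0\notin Q$ and $0\notin Q'$, boundedly many $k$ contribute at each point, and \eqref{expansion} converges absolutely and boundedly.

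The same construction with $\R^2$ in place of $\R^3$ expands $a$ in admissible pairs $(\phi^{1,\nu'},\phi^{2,\nu'})$, $\nu'\in\Z^4$, with coefficients $|a_{i,\nu'}|\lesssim\jp{\nu'}^{-100}$.

Insert both expansions in \eqref{operator} and restrict $i$ and $k$ to finite sets. For fixed cubes and fixed $\nu,\nu'$, the result is a model operator times a constant of size $O(\jp\nu^{54-100}\jp{\nu'}^{36-100})$. The cube roots of these constants are summable over $\Z^6\times\Z^4$. By Theorem \ref{model}, the truncated operators have $L^r$ norm $O(\mathcal N\|h\|_s)$, uniformly in the finite sets. They converge pointwise to $T_{ab}(F_1,F_2,h)$ by dominated convergence, and Fatou's lemma proves Theorems \ref{main} and \ref{general}. \qed

\begin{remark}\label{extension}
The operator extends boundedly to the full Lebesgue spaces, including $L^\infty$. Every input is an almost everywhere limit of Schwartz functions of no larger norm. Their convolutions with bumps converge pointwise, so Fatou's lemma extends Theorem \ref{model} to all inputs.

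Moreover, a series converges in $L^r$ if all its finite signed subsums are uniformly bounded there. Indeed, by Khintchine's inequality, its sums $v_l$ over disjoint finite blocks satisfy $(\sum_l|v_l|^2)^{1/2}\in L^r$, whence $\|v_l\|_r\to0$. So the expansion above, summed in $i$, then in $k$, and then in $\nu,\nu'$, converges in $L^r$ and defines the extension.
\end{remark}

\end{document}
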